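\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\B{\mathcal B}
\def\V{\mathcal V}
\def\dind{\delta^{\mathrm{ind}}}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{FR}{Theorem (Frankl--R\"odl)}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp exponent in the Frankl--R\"odl theorem]
{The sharp exponent in the Frankl--R\"odl theorem\\
\footnotesize Or: How large is a family that misses one intersection size?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $\ell$, the exponential growth rate of the largest
family of subsets of an $N$-element set in which no two members meet in exactly
$\ell$ points. For $\ell=\lfloor N/4\rfloor$ the answer is
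$(1.9378\ldots+o(1))^N$. The proof follows pairs of points of the hypercube
through their crossovers, which also appear in the Brunn--Minkowski inequality of Ollivier and
Villani. It also gives the sharp exponent for one forbidden Hamming distance,
and for uniform families, in wide ranges and with no primality assumption.
\end{abstract}

\maketitle

\section*{Introduction}

Let $T(N,\ell)$ be the largest size of a family of subsets of $\{1,\dots,N\}$
in which no two distinct members have exactly $\ell$ elements in common. Two
constructions come to mind. One can take all sets with more than $(N+\ell)/2$
elements, so that every intersection is too large \cite{Kat}. Or one can take
all sets with fewer than $\ell$ elements, so that every intersection is too
small. For fixed $\ell$ and large $N$, Frankl and F\"uredi \cite{FF84} showed
that the optimum is essentially the union of the two.

Erd\H os \cite{Erd} asked what happens when $\ell$ is proportional to $N$. The
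Frankl--R\"odl theorem \cite{FR} says that $T(N,\ell)\leq(2-\eps)^N$ when
$\eta N\leq\ell\leq(\frac12-\eta)N$, with $\eps>0$ depending on $\eta$. It does
not identify the best $\eps$. For $\ell=\lfloor N/4\rfloor$ its proof gives
$1.99^N$, while the first construction has about $1.9378^N$ members. Linear
algebra gives sharp bounds for families of $k$-element sets when $k-\ell$ is a
prime power \cite{FW}, but a family is free to use other values of $k$. As far
as we know, the growth rate of $T(N,\ell)$ had not been determined for any ratio
$\ell/N$ strictly between $0$ and $1/2$. We show that it is always given by the
better of the two constructions.

Our proof has a point in common with the curved Brunn--Minkowski inequality of Ollivier and
Villani \cite{OV}. They encode two points $a,b$ of the hypercube by
\emph{crossovers}, which copy some bits from $a$ and the others from $b$. They
then study the pairs that produce given crossovers, using the chain rule for
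entropy and a transport-entropy inequality. What matters here is that a
crossover $m$ lies on a geodesic:
\[
d(a,b)=d(a,m)+d(m,b).
\]
Once $m$ is known, the distance is a function of $a$ plus a function of $b$.
Each term can then be made constant by the pigeonhole principle, at polynomial
cost. We leave $m$ unspecified on a short window of coordinates, and use the
Frankl--R\"odl theorem there to make the last adjustment. The window is short
enough for its non-sharp constants to have no effect on the exponent.

Several ingredients are borrowed. Conditioning one word on its past and
the other on its future is familiar from Csisz\'ar's sum identity \cite{CK} and
from the work of Gargano, K\"orner and Vaccaro \cite{GKV}. Removing correlations
by revealing random coordinates goes back at least to \cite{Mon,RT}.
Lemma~\ref{lem:reg} is an energy argument in the style of \cite{FK}, and
Lemma~\ref{lem:exact} is a biased form of the Frankl--R\"odl theorem, close to
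results of \cite{FR,KL20}.

\section{Statement of results}

We identify sets with points of $\{0,1\}^N$ and write $d$ for the Hamming
distance. Logarithms are in base $2$, and $h(t)=-t\log t-(1-t)\log(1-t)$.

\subsection{One forbidden intersection.}

\begin{Thm}\label{thm:erdos}
If $\ell/N\to\lambda\in[0,\frac12]$, then
\[
\frac1N\log T(N,\ell)\longrightarrow
\max\Bigl\{h\Bigl(\frac{1+\lambda}2\Bigr),\,h(\lambda)\Bigr\}.
\]
\end{Thm}

Large sets win for $\lambda<1/3$, and small sets for $\lambda>1/3$. In
particular $T(N,\lfloor N/4\rfloor)^{1/N}$ tends to
$8\cdot3^{-3/8}5^{-5/8}=1.9378\ldots$ For $\ell>N/2$, the small sets already
fill half of the cube, so the theorem settles the growth rate in all cases.

There is a companion statement for the Erd\H os--S\'os problem. Let
$T(N,k,\ell)$ be the same maximum over families of $k$-element sets.

\begin{Thm}\label{thm:uniform}
If $k/N\to\kappa\in(0,\frac12]$ and $\ell/N\to\lambda\in(0,\kappa^2]$, then
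\[
\frac1N\log T(N,k,\ell)\longrightarrow h(\kappa-\lambda).
\]
\end{Thm}

The range covers intersection sizes up to that of two random $k$-element sets.
The lower bound comes from a family in which all intersections exceed $\ell$. So
in this range, forbidding one intersection size costs as much, up to a factor
$2^{o(N)}$, as forbidding it together with all smaller ones. The latter problem
was solved exactly by Ahlswede and Khachatrian \cite{AK}.

\subsection{One forbidden distance.}

Let $\alpha(N,D)$ be the largest size of a subset of $\{0,1\}^N$ with no two
points at distance exactly $D$. For odd $D$ it is at least $2^{N-1}$, so only
even $D$ is of interest.

\begin{Thm}\label{thm:dist}
If $D$ is even and $D/N\to\delta\in[\sqrt2-1,1]$, then
\[
\frac1N\log\alpha(N,D)\longrightarrow h(\delta/2).
\]
\end{Thm}

This is the exponent of a Hamming ball of diameter less than $D$, that is, of
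Kleitman's theorem \cite{Kle}. For $D=N/2$ it says that the orthogonality graph
on $\{\pm1\}^N$ has independence number $(4\cdot3^{-3/4}+o(1))^N$ for all $N$
divisible by $4$.

\subsection{Distances fill an interval.}

All three theorems follow from one statement about the distances that occur in
an arbitrary set. We write $S$ for Shannon entropy and $H(\cdot|\cdot)$ for
relative entropy.

Let $\B$ be an ordered partition of the coordinates into blocks. For a block
$B$, let $x_B$, $x_{<B}$ and $x_{>B}$ be the restrictions of $x$ to $B$, to the
earlier blocks and to the later blocks. Let $\mu$ be a probability measure on
$\{0,1\}^N$, and let $X,Y$ be independent with law $\mu$. The \emph{biases} of
$\mu$ for $\B$ are
\[
p_i(x)=\Pr(X_i=1\mid X_{<B}=x_{<B}),\qquad
q_i(y)=\Pr(Y_i=1\mid Y_{>B}=y_{>B})\qquad(i\in B).
\]
Let $I$ be an independent uniform coordinate, and put $p=p_I(X)$, $q=q_I(Y)$.

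Two bits with means $p$ and $q$ can be coupled so as to disagree with any
probability between
\[
\delta^-(p,q)=|p-q|\qquad\text{and}\qquad\delta^+(p,q)=1-|p+q-1|.
\]
Independent bits disagree with probability $\dind(p,q)=p(1-q)+q(1-p)$. We set
$\Delta^\pm=\E\,\delta^\pm(p,q)$. These two numbers depend only on $\mu$ and
$\B$.

\begin{Thm}\label{thm:interval}
Let $\eps>0$ and let $N$ be large enough in terms of $\eps$. Let
$A\subset\{0,1\}^N$ be a nonempty set in which all distances are even. Then
there are a probability measure $\mu$ on $A$ with $S(\mu)\geq\log\#A-\eps N$,
and an ordered partition $\B$, such that every even integer $D$ with
\[
\Delta^-+\eps\leq D/N\leq\Delta^+-\eps
\]
is the distance between two points of $A$.
\end{Thm}

\subsection{Limitations and open questions.}

We determine exponents only. The factors $2^{o(N)}$ are not made explicit, and
the exact extremal families remain unknown.

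The threshold $\sqrt2-1$ in Theorem~\ref{thm:dist} comes from a Cauchy--Schwarz
inequality and is probably not optimal. Some threshold is needed: for small
$\delta$, error-correcting codes are larger than balls. Similarly, we do not
know whether Theorem~\ref{thm:uniform} holds for all $\lambda\leq\kappa/2$, as
the prime case suggests.

\section{Two approaches to forbidden intersections}

We recall the two classical methods. Only the theorem quoted in
Section~\ref{sec:FR} is used later.

\subsection{Linear algebra (after Frankl and Wilson).}

If $k-\ell$ is a prime power and $k\geq2\ell+1$, then
$T(N,k,\ell)\leq\binom N{k-\ell-1}$ \cite{FW}. This has the exponent of
Theorem~\ref{thm:uniform}. Related arguments give the exact independence number
of the orthogonality graph when $N/4$ is a prime power \cite{Fra,IT}.

Keevash and Long \cite{KL17} reduced general parameters to the prime case, by
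splitting them into sums of primes and using dependent random choice. This gives
another proof of the Frankl--R\"odl theorem, but loses a constant factor in the
exponent.

\subsection{Density increments (after Frankl and R\"odl).}\label{sec:FR}

Frankl and R\"odl remove coordinates one at a time. At each step, either the
density of a pair of families increases or the set of forbidden values widens.
No arithmetic assumption is needed, and the result concerns two families
\cite[Theorem~1.4]{FR}.

\begin{FR}
For $0<\eta<1/4$ there is $\gamma>0$ such that the following holds for all large
$m$. If $U,U'\subset\{0,1\}^m$ satisfy $\#U\,\#U'>2^{-\gamma m}4^m$, then every
integer between $\eta m$ and $(\frac12-\eta)m$ equals $\#(u\cap u')$ for some
$u\in U$ and $u'\in U'$.
\end{FR}

Structural methods \cite{FF85,EKL,KZ} give exact values of $T(N,k,\ell)$ without
primality, but require $\ell$ to be much smaller than $k$.

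\section{Distances on average}

We first prove an easy version of Theorem~\ref{thm:interval}, in which $D$ is
only required to be the \emph{mean} distance of a random pair.

For a block $B$, let $\mu_B^x$ be the law of $X_B$ given $X_{<B}=x_{<B}$, and
let $\bar\mu_B^y$ be the law of $Y_B$ given $Y_{>B}=y_{>B}$.

\begin{Lem}[Coupling through crossovers]\label{lem:cross}
Suppose that for each block $B$ and each value of $(x_{<B},y_{>B})$ we are given
a coupling $\pi_B$ of $\mu_B^x$ and $\bar\mu_B^y$. Then there is a coupling
$(X',Y')$ of $\mu$ with itself such that, for every block $B$:
\begin{itemize}
\item $X'_{\leq B}$ and $Y'_{>B}$ are independent;
\item given $(X'_{<B},Y'_{>B})$, the pair $(X'_B,Y'_B)$ has law $\pi_B$.
\end{itemize}
\end{Lem}

\begin{proof}
Draw $Y'$ from $\mu$ and build $X'$ from left to right. Assume that $X'_{<B}$
has been built, has the right law, and is independent of $Y'_{\geq B}$. Given
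$(X'_{<B},Y'_{>B})$, the block $Y'_B$ then has law $\bar\mu_B^{Y'}$, which is
the second marginal of $\pi_B$. Draw $X'_B$ from $\pi_B$ conditioned on its
second component being $Y'_B$. This gives the second property. In particular,
given $(X'_{<B},Y'_{>B})$, the block $X'_B$ has law $\mu_B^{X'}$. So
$X'_{\leq B}$ has the right law and is independent of $Y'_{>B}$.
\end{proof}

The points $(X'_{\leq B},Y'_{>B})$ are crossovers of $X'$ and $Y'$, and they lie
along a geodesic from $Y'$ to $X'$. The lemma says that the two halves of each
crossover are independent, however strongly $X'$ and $Y'$ are correlated. If the
blocks are single coordinates, it shows that every number between $N\Delta^-$
and $N\Delta^+$ is the mean distance under some coupling.

We now estimate this interval, for arbitrary blocks. Put $\phi(t)=\min(t,1-t)$.

\begin{Lem}[Size of the interval]\label{lem:size}
\leavevmode
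\begin{enumerate}
\item[(a)] If $t\in[0,1]$ and $S(\mu)\geq Nh(t/2)$, then $\Delta^+\geq t$ and
$\Delta^-\leq(1-t)/\sqrt2$.
\item[(b)] We have $\E\,\phi(p)\phi(q)\geq\frac14(\Delta^+-\Delta^-)^2$.
\item[(c)] If $\mu$ is carried by $k$-element sets, then
$\Delta^-\leq2\frac kN(1-\frac kN)-\frac12(\Delta^+-\Delta^-)^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
Given $I=i$, the variables $p$ and $q$ are independent and have the same mean
$r_i=\Pr(X_i=1)$.

(a) The chain rule and subadditivity give $N\,\E h(p)\geq S(\mu)$. Now
$h(p)=g((1-2p)^2)$, where
\[
g(z)=1-\frac1{\ln2}\sum_{j\geq1}\frac{z^j}{2j(2j-1)}
\]
is concave and decreasing. Hence $\E(1-2p)^2\leq(1-t)^2$, and the same holds for
$q$. It follows that
\[
\E|p+q-1|\leq\E|p-\tfrac12|+\E|q-\tfrac12|\leq1-t.
\]
It also follows that
\[
(\Delta^-)^2\leq\E(p-q)^2=\E(p-r_I)^2+\E(q-r_I)^2
\leq\E(p-\tfrac12)^2+\E(q-\tfrac12)^2\leq\tfrac12(1-t)^2.
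\]

(b) We have $\delta^+-\delta^-=2\min(\phi(p),\phi(q))$. Apply Jensen's
inequality to $\phi(p)\phi(q)\geq\min(\phi(p),\phi(q))^2$.

(c) We have $\delta^-=\dind-2\min(p(1-q),q(1-p))\leq\dind-2\phi(p)\phi(q)$.
Moreover $\E\,\dind=2\,\E\,r_I(1-r_I)\leq2\frac kN(1-\frac kN)$, because
$\E r_I=k/N$. Conclude with (b).
\end{proof}

A mean value need not be attained. Two tasks remain: to make the distance
concentrate around its mean, and then to hit a prescribed value exactly.

\section{Nearly product measures}

For product measures, the exact step follows from the Frankl--R\"odl theorem.

\begin{Lem}[Exact distances near the mean]\label{lem:exact}
For every $c>0$ there is $\beta>0$ such that the following holds when $n$ is
large in terms of $c$. Let $P,Q$ be product measures on $\{0,1\}^n$ whose means
$p_i,q_i$ satisfy $\sum_i\phi(p_i)\phi(q_i)\geq cn$. Let
$U,U'\subset\{0,1\}^n$ satisfy $P(U)Q(U')\geq2^{-\beta n}$. Let $t$ be an
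integer with
\[
\Bigl|t-\sum_i\dind(p_i,q_i)\Bigr|\leq cn/4 .
\]
If all distances between $U$ and $U'$ have the parity of $t$, then one of them
equals $t$.
\end{Lem}

\begin{proof}
Take $\gamma$ from the Frankl--R\"odl theorem with $\eta=1/16$, and decrease it
so that $\gamma<1-h(7/16)$. Put $\beta=\min(c\gamma,c^2/8)$.

Under $P\otimes Q$, each of the four values of $(u_i,u'_i)$ has probability at
least $\phi(p_i)\phi(q_i)$. So we may sample in two stages. First, independently
for each $i$, declare $i$ \emph{free} with probability $4\phi(p_i)\phi(q_i)$,
and otherwise draw $(u_i,u'_i)$ from the remaining part of its law. Then fill
the free coordinates of $u$ and $u'$ with independent fair bits.

Let $m$ be the number of free coordinates, and $t_0$ the number of disagreements
among the others. We have $\E m\geq4cn$ and
$\E(t_0+m/2)=\sum_i\dind(p_i,q_i)$. By Hoeffding's inequality, outside an event
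of probability $3e^{-c^2n/8}\leq2^{-\beta n-1}$,
\[
m\geq2cn\qquad\text{and}\qquad|t-t_0-m/2|\leq cn/2\leq m/4 .
\]
Hence some outcome of the first stage satisfies these inequalities and leaves
sections of $U$ and $U'$ in $\{0,1\}^m$ whose densities have product at least
$2^{-\beta n-1}$.

Keep only the most frequent weights $k$ and $k'$ in the two sections. The
product of the densities is still at least
$2^{-\beta n-1}/(m+1)^2>2^{-\gamma m}$. By the choice of $\gamma$, both $k$ and
$k'$ are within $m/16$ of $m/2$. So $l=(k+k'-t+t_0)/2$ lies in $[m/16,7m/16]$,
and it is an integer by the parity assumption. The Frankl--R\"odl theorem gives
a pair whose free parts meet in $l$ points. Its distance is $t_0+k+k'-2l=t$.
\end{proof}

Next, a random ordering makes the conditional law of a typical block close to a
product measure.

\begin{Lem}[Random blocks]\label{lem:order}
Cut the positions $1,\dots,N$ into intervals of length at most $w$. Assign the
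coordinates to the positions uniformly at random, and let $\B$ be the resulting
ordered partition. For any random point $X$ of $\{0,1\}^N$, the quantity
\[
\sum_{B\in\B}\sum_{i\in B}S(X_i\mid X_{<B})-S(X)
\]
has mean at most $w$. The same holds with $X_{>B}$ in place of $X_{<B}$.
\end{Lem}

\begin{proof}
Let $s_j$ be the mean entropy of a random coordinate given $j-1$ other random
coordinates. Then $1\geq s_1\geq\dots\geq s_N\geq0$ and $S(X)=\sum_js_j$. An
interval $[j,j']$ contributes $\sum_{k=j}^{j'}(s_j-s_k)\leq w(s_j-s_{j'})$ to
the mean, and these bounds add up to at most $w$. For the second claim, reverse
the order.
\end{proof}

Finally, we need some functions of two independent points to be nearly constant.
Call $G:A\times A\to\mathbb R$ a \emph{kernel} if
$G(x,y)=\langle f(x),g(y)\rangle$, where $f$ and $g$ take values in the unit
ball of a Hilbert space.

\begin{Lem}[Flattening kernels]\label{lem:reg}
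Let $G_1,\dots,G_r$ be kernels on a finite set $A$, and let $\theta>0$. There is
a partition of $A$ into cells, of entropy at most $8r/\theta^2$ under the
uniform measure, with the following property. If $X,Y$ are independent and
uniform in any one cell, then $\E|G_j(X,Y)-\E G_j(X,Y)|\leq\theta$ for all $j$.
\end{Lem}

\begin{proof}
Let $F=(f_1,g_1,\dots,f_r,g_r)$, so that $\|F\|^2\leq2r$. Choose the partition
$\mathcal P$ that maximizes
\[
\E\,\|\E[F\mid\mathcal P]\|^2-(\theta/2)^2S(\mathcal P).
\]
Comparison with the trivial partition gives the entropy bound.

Now work inside one cell, and let a bar denote the average over it. Given $v$
with $\|v\|\leq1$, split the cell according to the sign $\sigma$ of
$\langle F-\bar F,v\rangle$. This increases $S(\mathcal P)$ by at most the
measure of the cell. By maximality,
$\E\|\E[F\mid\sigma]-\bar F\|^2\leq(\theta/2)^2$. Therefore
\[
\E|\langle F-\bar F,v\rangle|
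=\E|\langle\E[F\mid\sigma]-\bar F,v\rangle|\leq\theta/2 .
\]
Apply this to each of the two terms in
\[
G_j(X,Y)-\E G_j(X,Y)=\langle f_j(X)-\bar f_j,g_j(Y)\rangle
+\langle\bar f_j,g_j(Y)-\bar g_j\rangle,
\]
conditioning on $Y$ in the first.
\end{proof}

We will also use Marton's inequality \cite{Mar}. Let $W_1$ be the transportation
distance for the Hamming metric. If $P$ is a product measure on $\{0,1\}^n$ and
$\xi$ is any probability measure, then
\begin{equation}\label{eq:marton}
W_1(\xi,P)^2\leq\tfrac{\ln2}2\,n\,H(\xi|P)\leq n\,H(\xi|P).
\end{equation}

\section{From mean distances to exact distances}

We now prove Theorem~\ref{thm:interval}. Put $c=\eps^2/4$ and take $\beta$ from
Lemma~\ref{lem:exact}. We choose an integer $M$ large in terms of $\eps$, then a
multiple $K$ of $M$ large in terms of $M$, and finally $N$ large in terms of $K$.

\subsection{Choosing the blocks and the measure.}

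Cut the positions into $K$ intervals whose lengths differ by at most one, and
group them into $M$ runs of $K/M$ consecutive intervals. An ordering of the
coordinates then gives two ordered partitions. The first, $\B$, consists of $K$
\emph{blocks} of size at most $2N/K$. The second, $\V$, consists of $M$
\emph{windows} of size between $N/(2M)$ and $2N/M$.

Let $\mu_0$ be the uniform measure on $A$. Let $\tilde p_i,\tilde q_i$ be its
biases for $\B$, and $\hat p_i,\hat q_i$ its biases for $\V$. For a block $B$,
let $P_B^x$ and $Q_B^y$ be the product measures on $\{0,1\}^B$ with means
$\tilde p_i(x)$ and $\tilde q_i(y)$. For any probability measure $\mu$ on $A$,
and $X,Y$ with law $\mu$, put
\[
H_B(\mu)=\E\,H(\mu_B^X|P_B^X)+\E\,H(\bar\mu_B^Y|Q_B^Y),\qquad
H_\B(\mu)=\sum_{B\in\B}H_B(\mu).
\]
Define $P_V^x$, $Q_V^y$, $H_V$ and $H_\V$ in the same way for windows, using
$\hat p_i$ and $\hat q_i$. By the chain rule,
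\begin{equation}\label{eq:linear}
H_\B(\mu)+2S(\mu)=-\int\sum_{B\in\B}\log\bigl(P_B^x(x_B)\,Q_B^x(x_B)\bigr)\,d\mu(x),
\end{equation}
which is linear in $\mu$. The same is true for $\V$.

In particular, $H_\B(\mu_0)$ is the sum of the two quantities in
Lemma~\ref{lem:order}, and so is $H_\V(\mu_0)$ for the partition $\V$. We can
therefore fix an ordering with
\[
K\,H_\B(\mu_0)+M\,H_\V(\mu_0)\leq8N .
\]

For $t\in[0,1]$, let $e(t)\in L^2[0,1]$ be equal to $1$ on $[0,t]$ and to $-1$
elsewhere. Then
\[
\langle e(p),e(q)\rangle=1-2\delta^-(p,q),\qquad
\langle e(p),e(1-q)\rangle=2\delta^+(p,q)-1,
\]
and also $(1-2p)(1-2q)=1-2\dind(p,q)$. So the averages of
$1-2\delta^\pm(\tilde p_i(x),\tilde q_i(y))$ over a block are kernels, and so is
the average of $1-2\dind(\hat p_i(x),\hat q_i(y))$ over a window. Apply
Lemma~\ref{lem:reg} to these $2K+M$ kernels with $\theta=1/\sqrt K$. The entropy
$C$ of the resulting partition is bounded in terms of $K$.

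Pick a cell with probability proportional to its size, and let $\mu$ be uniform
on it. The mean of $\log\#A-S(\mu)$ is $C$. By \eqref{eq:linear}, the means of
$H_\B(\mu)$ and $H_\V(\mu)$ exceed their values at $\mu_0$ by $2C$. So the mean
of
\[
K\,H_\B(\mu)+M\,H_\V(\mu)+K(\log\#A-S(\mu))
\]
is at most $8N+5KC\leq9N$. All three terms are nonnegative, so we can fix a cell
for which
\begin{equation}\label{eq:cell}
H_\B(\mu)\leq9N/K,\qquad H_\V(\mu)\leq9N/M,\qquad S(\mu)\geq\log\#A-9N/K .
\end{equation}
These $\mu$ and $\B$ are the ones in the theorem.

From now on $X,Y$ are independent with law $\mu$. All forward biases are
evaluated at $X$, and all backward biases at $Y$. By Lemma~\ref{lem:reg},
\begin{equation}\label{eq:flat}
\E|Z-\E Z|\leq\#J/\sqrt K
\end{equation}
if $Z=\sum_{i\in J}\delta^\pm(\tilde p_i,\tilde q_i)$ for a block $J$, or if
$Z=\sum_{i\in J}\dind(\hat p_i,\hat q_i)$ for a window $J$. By
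\eqref{eq:marton}, \eqref{eq:cell} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:W1}
\sum_{B\in\B}\E\bigl[W_1(\mu_B^X,P_B^X)+W_1(\bar\mu_B^Y,Q_B^Y)\bigr]
\leq\sqrt{2N\,H_\B(\mu)}\leq5N/\sqrt K .
\end{equation}
The same holds for windows, with $M$ in place of $K$. Let $p_i,q_i$ be the
biases of $\mu$ for $\B$, and $p'_i,q'_i$ its biases for $\V$. Since $W_1$
bounds the sum of the differences of the coordinate means, we get
\begin{equation}\label{eq:close}
\sum_i\E\bigl(|p_i-\tilde p_i|+|q_i-\tilde q_i|\bigr)\leq\frac{5N}{\sqrt K},
\qquad
\sum_i\E\bigl(|p'_i-\hat p_i|+|q'_i-\hat q_i|\bigr)\leq\frac{5N}{\sqrt M}.
\end{equation}

\subsection{Choosing the window.}

Let $D$ be as in the theorem. Then $\Delta^+-\Delta^-\geq2\eps$, so
Lemma~\ref{lem:size}(b) gives $\sum_i\E\,\phi(p_i)\phi(q_i)\geq4cN$.

The bias $p'_i$ is a conditional expectation of $p_i$, and $\phi$ is concave, so
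$\E\phi(p'_i)\geq\E\phi(p_i)$. Likewise $\E\phi(q'_i)\geq\E\phi(q_i)$. Put
$\Phi_V=\sum_{i\in V}\phi(\hat p_i)\phi(\hat q_i)$. Using the independence of
$X$ and $Y$, then \eqref{eq:close} and \eqref{eq:cell}, we obtain
\[
\sum_{V\in\V}\Bigl(\E\Phi_V-\frac{\sqrt M}4H_V(\mu)\Bigr)
\geq4cN-\frac{5N}{\sqrt M}-\frac{9N}{4\sqrt M}\geq2cN .
\]
Fix a window $V$ whose term in this sum is at least $2cn$, where $n=\#V$. Since
$0\leq\Phi_V\leq n/4$, we have
\begin{equation}\label{eq:window}
H_V(\mu)\leq n/\sqrt M\qquad\text{and}\qquad\Pr(\Phi_V\geq cn)\geq4c .
\end{equation}
Let $L$ and $R$ be the sets of coordinates before and after $V$. For $i\in V$,
the bias $\hat p_i$ depends only on $X_L$, and $\hat q_i$ only on $Y_R$.

\subsection{Steering the distance outside the window.}

For $s\in[0,1]$ put $\delta_s=(1-s)\delta^-+s\delta^+$, and set
\[
D_L=\sum_{i\in L}\E\,\delta_s(\tilde p_i,\tilde q_i),\qquad
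D_V=\sum_{i\in V}\E\,\dind(\hat p_i,\hat q_i),\qquad
D_R=\sum_{i\in R}\E\,\delta_s(\tilde p_i,\tilde q_i).
\]
By \eqref{eq:close}, their sum differs from $N\Delta^-$ at $s=0$, and from
$N\Delta^+$ at $s=1$, by at most $n+5N/\sqrt K\leq\eps N$. So we can fix $s$
with
\[
D_L+D_V+D_R=D .
\]

For a block $B$ and given $(x_{<B},y_{>B})$, define $\pi_B$ by gluing three
couplings. The first is an optimal coupling of $\mu_B^x$ with $P_B^x$. The
second couples $P_B^x$ with $Q_B^y$ independently in each coordinate, with
disagreement probabilities $\delta_s(\tilde p_i(x),\tilde q_i(y))$. The third is
an optimal coupling of $Q_B^y$ with $\bar\mu_B^y$.

Let $(X',Y')$ be given by Lemma~\ref{lem:cross}. For each $B$, the pair
$(X'_{<B},Y'_{>B})$ has the same law as $(X_{<B},Y_{>B})$, so \eqref{eq:flat}
and \eqref{eq:W1} apply to it. The difference between $d(X'_B,Y'_B)$ and
$\sum_{i\in B}\E\,\delta_s(\tilde p_i,\tilde q_i)$ has three sources:
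\begin{itemize}
\item the two optimal couplings, whose cost is bounded in \eqref{eq:W1};
\item the fluctuation of a sum of $\#B$ independent bits, which is at most
$\sqrt{\#B}$ on average;
\item the fluctuation of $\sum_{i\in B}\delta_s(\tilde p_i,\tilde q_i)$, which
is bounded in \eqref{eq:flat}.
\end{itemize}
Summing over the blocks in $L$ gives
\[
\E\,|d(X'_L,Y'_L)-D_L|\leq\frac{5N}{\sqrt K}+\sqrt{KN}+\frac N{\sqrt K}
\leq\frac{7N}{\sqrt K}.
\]
The same bound holds for $R$.

All we keep from this coupling is that suitable completions exist. For
$x,y\in A$ define
\begin{align*}
e_L(x,y)&=\min\{\,|d(x_L,b_L)-D_L|:\ b\in A,\ b_{V\cup R}=y_{V\cup R}\},\\
e_R(x,y)&=\min\{\,|d(a_R,y_R)-D_R|:\ a\in A,\ a_{L\cup V}=x_{L\cup V}\}.
\end{align*}
The first depends only on $(x_L,y_{V\cup R})$, and the second only on
$(x_{L\cup V},y_R)$. Each of these crossovers has the same law for $(X',Y')$ as
for the independent pair $(X,Y)$. Taking $b=Y'$ and $a=X'$ in the minima, we get
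\begin{equation}\label{eq:complete}
\E\,e_L(X,Y)\leq7N/\sqrt K,\qquad\E\,e_R(X,Y)\leq7N/\sqrt K .
\end{equation}

\subsection{Hitting the distance inside the window.}

Consider the following three conditions on $(X,Y)$:
\begin{enumerate}
\item[(i)] $\Phi_V\geq cn$ and
$\bigl|\sum_{i\in V}\dind(\hat p_i,\hat q_i)-D_V\bigr|\leq cn/12$;
\item[(ii)] $e_R(X,Y)\leq cn/12$ and $\mu_V^X(X_V)\leq2^{\beta n/3}P_V^X(X_V)$;
\item[(iii)] $e_L(X,Y)\leq cn/12$ and
$\bar\mu_V^Y(Y_V)\leq2^{\beta n/3}Q_V^Y(Y_V)$.
\end{enumerate}

By \eqref{eq:flat}, \eqref{eq:complete} and Markov's inequality, each of the
three bounds by $cn/12$ fails with probability at most $168M/(c\sqrt K)$. Next
let $\Lambda=\log(\mu_V^X(X_V)/P_V^X(X_V))$. Its mean is at most $n/\sqrt M$ by
\eqref{eq:window}. Its negative part has mean at most $1$, because
$z\log(1/z)\leq1$ on $[0,1]$. Hence
\[
\Pr(\Lambda>\beta n/3)\leq\frac3\beta\Bigl(\frac1{\sqrt M}+\frac1n\Bigr),
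\]
and the same bound holds for the ratio in (iii). With our choice of $M$, $K$ and
$N$, these five failure probabilities add up to at most $2c$. By
\eqref{eq:window}, conditions (i)--(iii) hold together with probability at least
$2c$.

Fix a value $(x_L,y_R)$ of $(X_L,Y_R)$ given which they hold with probability at
least $2c$. This is the crossover that we fix, with the window left blank. It
determines $P=P_V^x$ and $Q=Q_V^y$, and it satisfies (i). Condition (ii) now
concerns only $X_V$, and condition (iii) only $Y_V$, and these two variables are
conditionally independent. So the sets $U_0$ and $U'_0$ of values satisfying
(ii) and (iii) obey
\[
P(U_0)\,Q(U'_0)\geq2c\,2^{-2\beta n/3}.
\]

For each $u\in U_0$ and $u'\in U'_0$, choose points of $A$ that attain the
minima $e_R$ and $e_L$. They have the form
\[
a(u)=(x_L,\ u,\ a_R(u)),\qquad b(u')=(b_L(u'),\ u',\ y_R).
\]
By the pigeonhole principle there are $U\subset U_0$ and $U'\subset U'_0$ on
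which $d(a_R(u),y_R)$ and $d(x_L,b_L(u'))$ take constant values $r$ and $l$, and
such that
\[
P(U)\,Q(U')\geq\frac{2c\,2^{-2\beta n/3}}{(N+1)^2}\geq2^{-\beta n}.
\]
For all $u\in U$ and $u'\in U'$ we then have
\[
d(a(u),b(u'))=l+d(u,u')+r .
\]
Put $t=D-l-r$. The left-hand side above and $D$ are even, so every $d(u,u')$ has
the parity of $t$. By (i)--(iii) and $D=D_L+D_V+D_R$,
\[
\Bigl|t-\sum_{i\in V}\dind(\hat p_i,\hat q_i)\Bigr|\leq3\cdot\frac{cn}{12}
=\frac{cn}4 .
\]
Lemma~\ref{lem:exact} gives a pair with $d(u,u')=t$, that is,
$d(a(u),b(u'))=D$. This proves Theorem~\ref{thm:interval}.

\section{Forbidden distances and intersections}

In each upper bound below we may pass to a subsequence of values of $N$.

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
A ball of radius $D/2-1$ gives the lower bound.

For the upper bound, let $A$ avoid the distance $D$, and suppose that
$\frac1N\log\#A\to\rho>h(\delta/2)$. After discarding at most half of $A$, all
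weights have the same parity, so all distances are even. Choose $t\in(\delta,1)$
with $h(t/2)<\rho$. Apply Theorem~\ref{thm:interval} with $\eps<\rho-h(t/2)$.
For large $N$, Lemma~\ref{lem:size}(a) gives $\Delta^+\geq t$ and
$\Delta^-\leq(1-t)/\sqrt2$. Since $\delta\geq\sqrt2-1$,
\[
\frac{1-t}{\sqrt2}<\frac{1-\delta}{\sqrt2}\leq\delta<t .
\]
So if $\eps$ is small enough, $D$ is a distance in $A$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Put $\gamma=\kappa-\lambda$ and $s=\lambda/(1-2\gamma)\in(0,1)$. Let
$j=\lfloor\gamma sN\rfloor$ and $w=\ell+1+2j$, so that $w/N\to s$. Take all
$k$-element sets that miss exactly $j$ elements of $\{1,\dots,w\}$. Any two
share at least $\ell+1$ elements, and their number is
\[
\binom wj\binom{N-w}{k-\ell-1-j}=2^{(h(\gamma)+o(1))N}.
\]

For the upper bound, let $A$ be a family of $k$-element sets avoiding the
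intersection size $\ell$. Its distances are even, and it avoids $D=2(k-\ell)$.
Suppose that $\frac1N\log\#A\to\rho>h(\gamma)$, and choose $t\in(2\gamma,1)$
with $h(t/2)<\rho$. Put $v=2\kappa(1-\kappa)$, and note that $v\leq2\gamma$
because $\lambda\leq\kappa^2$.

Apply Theorem~\ref{thm:interval} with $\eps<\rho-h(t/2)$.
Lemma~\ref{lem:size}(a) gives $\Delta^+\geq t$. Lemma~\ref{lem:size}(c) gives
first $\Delta^-\leq v+o(1)$, and then
\[
\Delta^-\leq v-\tfrac12(t-v)^2+o(1).
\]
As $D/N\to2\gamma\in[v,t)$, a small enough $\eps$ again gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erdos}]
The two constructions of the introduction give the lower bound. Put
$\lambda^*=\max(\lambda,\frac{1-\lambda}2)\in[\frac13,\frac12]$, so that the
claimed limit is $h(\lambda^*)$.

Given a family avoiding $\ell$, let $A$ consist of its members of the most
frequent size $k$. This loses a factor of at most $N+1$. We may assume that
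$k/N\to\kappa$ and $\frac1N\log\#A\to\rho$, and we must show that
$\rho\leq h(\lambda^*)$. Since $\rho\leq h(\kappa)$, we may also assume that
$\lambda^*<\kappa<1-\lambda^*$. Then $\gamma=\kappa-\lambda$ satisfies
\[
0<\gamma<1-\lambda^*-\lambda\leq\frac{1-\lambda}2\leq\lambda^* .
\]
The set $A$ avoids the even distance $D=2(k-\ell)$, and $D/N\to2\gamma$.

If $\gamma\geq2/9$, then $2\gamma>\sqrt2-1$, and Theorem~\ref{thm:dist} gives
$\rho\leq h(\gamma)\leq h(\lambda^*)$.

Otherwise let $n=2\lfloor9D/8\rfloor$, so that $n\leq N$ for large $N$,
$n/N\to9\gamma/2$ and $D/n\to4/9$. We have $\frac92(1-h(2/9))>1.06$. So
Theorem~\ref{thm:dist}, applied in dimension $n$, gives for large $N$
\begin{equation}\label{eq:sub}
\alpha(n,D)\leq2^{-\gamma N}\binom n{n/2}.
\end{equation}

If $1/9\leq\gamma<2/9$, split the cube into subcubes of dimension $n$. By
\eqref{eq:sub},
\[
\rho\leq1-\gamma\leq8/9<h(1/3)\leq h(\lambda^*).
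\]

Finally, if $\gamma<1/9$, then $n/2<\min(k,N-k)$ for large $N$. Choose a random
set $J$ of $n$ coordinates, and a random set $J'$ of $k-n/2$ coordinates outside
$J$. Among the $\binom n{n/2}$ sets obtained by adding half of $J$ to $J'$, at
most $\alpha(n,D)$ belong to $A$. A uniform choice among these sets is a uniform
$k$-element set, so \eqref{eq:sub} gives $\#A\leq2^{-\gamma N}\binom Nk$. The
function $h$ is concave, and $h'(\lambda^*)\leq1$ because $\lambda^*\geq1/3$.
Therefore
\[
\rho\leq h(\kappa)-\gamma\leq h(\lambda^*)+(\kappa-\lambda^*)-\gamma
\leq h(\lambda^*).\qedhere
\]
\end{proof}

\end{document}
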